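\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\lcd}{\operatorname{lcd}}
\newcommand{\proj}{\operatorname{proj}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\lt}{\otimes^{\mathrm{L}}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\makeatletter
\let\c@equation\c@theorem
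\makeatother

\begin{document}

\title[Cohomological dimension without $\chi$]{Cohomological dimension and Hilbert series without the $\chi$ condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stafford and Van den Bergh asked whether every noetherian connected graded algebra has finite cohomological dimension. We prove that the answer is yes for every such algebra which has a dualizing complex, balanced or not, and in particular for every algebra of finite injective dimension. In characteristic zero, all finitely generated modules over these algebras have rational Hilbert series. No $\chi$ condition is assumed. We also show that the Artin--Schelter Gorenstein condition on the trivial module forces the injective dimension to be finite. Finally, over an arbitrary noetherian connected graded algebra with algebraically closed base field, a module with bounded Hilbert function has only finitely many nonzero cohomology groups, and its Hilbert function is eventually periodic.
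\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a connected graded algebra over a field $k$ which is noetherian on both sides. Artin and Zhang \cite{AZ} attached to $A$ a noncommutative projective scheme $\proj A$, together with a cohomology theory. Two hypotheses make this theory behave like its commutative model: the condition $\chi$, and finiteness of the cohomological dimension. By a theorem of Van den Bergh \cite{VdB}, both hold on both sides exactly when $A$ has a balanced dualizing complex.

The first hypothesis can fail for very natural rings. Rogalski's generic surfaces \cite{Ro} are noetherian maximal orders, generated in degree one, for which $\chi_2$ fails. He showed that their cohomological dimension is nevertheless finite, and observed that no graded algebra was known for which it is infinite. Stafford and Van den Bergh \cite[page 194]{StVdB} ask whether the noetherian property alone is enough. Finiteness has since been proved for na\"ive blowups at a point \cite{KRS}, for noetherian geometric idealizers \cite{Si1}, and for a large class of birationally commutative surfaces \cite{Si2}. Each of these proofs uses a description of the ring by sheaves on a commutative variety. In the other direction, Sierra \cite{Si1} found a ring of infinite right cohomological dimension which is right noetherian but not left noetherian.

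Our first result needs no underlying variety and no form of $\chi$.

\begin{theorem}[Theorem~\ref{thm cd}]\label{intro cd}
If $A$ has a dualizing complex, then $A$ has finite left and right cohomological dimension. In particular this is true if $A$ has finite injective dimension on both sides. \hfill $\Box$
\end{theorem}

The dualizing complex is not required to be balanced. This is a real extension of the usual setting. For example, the noetherian algebras of Rogalski and Sierra \cite{RS} have global dimension $4$, so they are dualizing complexes over themselves, but they fail $\chi$. The closest earlier result we know is that of Chan \cite{Ch}, who treats pre-balanced dualizing complexes; in that case $\chi$ holds.

There is a parallel problem about growth. Stephenson and Zhang \cite{SZ} proved that $A$ always has subexponential growth, and that its GK-dimension is finite when its global dimension is finite. In the latter case the Hilbert series is rational because $k$ has a finite free resolution. It is not known whether the Hilbert series of every noetherian $A$ is rational, or even whether the GK-dimension is always finite. We replace global dimension by injective dimension, and more.

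\begin{theorem}[Theorem~\ref{thm rational}]\label{intro rational}
Suppose that $\operatorname{char} k=0$ and that $A$ has a dualizing complex. Then every finitely generated graded $A$-module has a rational Hilbert series, all of whose nonzero poles are roots of unity. In particular its GK-dimension is a finite integer. \hfill $\Box$
\end{theorem}

Theorem~\ref{intro cd} rests on a criterion for finite cohomological dimension which involves only the two modules $A$ and $k$ (Theorem~\ref{thm criterion}). The same criterion shows that one clause in the definition of an Artin--Schelter Gorenstein algebra is redundant. For commutative local rings the corresponding fact is due to Bass \cite{Ba}, whose proof uses localization at prime ideals.

\begin{theorem}[Theorem~\ref{thm gor}]\label{intro gor}
If $\bigoplus_i\Ext^i_A(k,A)$ and $\bigoplus_i\Ext^i_{A^{\op}}(k,A)$ are both one-dimensional, then $A$ has finite injective dimension on both sides. \hfill $\Box$
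\end{theorem}

Much of what is known about noetherian graded rings, including the failure of the strong noetherian property in \cite{Ro}, is detected by point modules. Our last result shows that point modules, and their analogues of higher multiplicity, can never detect a counterexample to either of the two problems above. It makes no homological assumption on $A$.

\begin{theorem}[Theorem~\ref{thm bounded}]\label{intro bounded}
Let $k$ be algebraically closed, and let $M$ be a finitely generated graded $A$-module with bounded Hilbert function. Then the Hilbert function of $M$ is eventually periodic, and the local cohomology $H^i_\m(M)$ vanishes for $i\gg0$. \hfill $\Box$
\end{theorem}

We do not settle either problem for all noetherian algebras, and our proof of Theorem~\ref{intro rational} does not work in positive characteristic. We also do not claim that the rings of \cite{Ro} have dualizing complexes. Section~\ref{sec remarks} says exactly which steps would have to be supplied in general.

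Several of our tools are borrowed. Lemma~\ref{lem complete} is a graded form of the duality between local cohomology and completion \cite{GM}. The nonvanishing argument in \S\ref{sec gor} is modelled on Hochster's canonical element \cite{Ho}. In \S\ref{sec hilbert} we pair Hochschild homology with modules by traces, as in noncommutative Riemann--Roch theorems \cite{Sh}, and we apply Nakayama's lemma to a shift operator, as Milnor did for infinite cyclic coverings \cite{Mi}. The use of ultraproducts in \S\ref{sec bounded} follows \cite{DS}.

\section{Basic definitions}

This section collects notation and a few standard facts. Throughout, $A$ is a connected $\NN$-graded $k$-algebra which is left and right noetherian. We do not assume that it is generated in degree one. We write $\m=A_{\geq1}$ and $T_n=A/A_{\geq n}$, so that $T_1=k$.

All modules are $\ZZ$-graded. An $A$-module is a right module, left modules are modules over $A^{\op}$, and bimodules are modules over $A^e=A^{\op}\otimes_kA$. The shift $M(n)$ is given by $M(n)_i=M_{n+i}$. The symbols $\Hom$ and $\Ext$ denote the graded groups obtained by summing over all shifts, and $M^*$ is the graded vector space dual. For a complex, \emph{degree} always refers to the internal grading and \emph{place} to the cohomological one, and we put $H_q=H^{-q}$. Derived categories of graded modules are written $D(A)$, $D(A^{\op})$ and $D(A^e)$.

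A finitely generated module has a minimal resolution by finitely generated free modules. Hence $\Tor_q^A(M,k)$ is finite dimensional for each $q$ whenever $M$ is a bounded complex with finitely generated cohomology. The following uniform statement about tails will be used in \S\ref{sec bounded}.

\begin{lemma}\label{lem tails}
Let $M$ be a finitely generated module and let $i\geq0$. There is a constant $c$ such that, for all $n\geq0$ and all $q\leq i$, the space $\Tor_q^A(M_{\geq n},k)$ is concentrated in the degrees from $n$ to $n+c$.
\end{lemma}

\begin{proof}
The lower bound is clear. The module $M/M_{\geq n}$ is filtered by shifts $k(-j)$ with $j<n$, so the upper bound follows from the long exact sequence for $M_{\geq n}\subseteq M$.
\end{proof}

An element of an $A$-module $M$ is \emph{torsion} if some $A_{\geq n}$ kills it. The torsion elements form a submodule $\Gamma_\m(M)$, and the derived functors of $\Gamma_\m$ are
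\[
H^i_\m(M)=\varinjlim_n\Ext^i_A(T_n,M).
\]
They commute with direct limits. We put
\[
\lcd A=\sup\{i\mid H^i_\m(M)\neq0\text{ for some $A$-module }M\}.
\]
For $i\geq1$, the $i$th cohomology group of $M$ on $\proj A$ is $H^{i+1}_\m(M)_0$ \cite[Proposition~7.2]{AZ}. Thus $A$ has \emph{finite right cohomological dimension} if and only if $\lcd A<\infty$. We say that $A$ satisfies $\chi$ on the right if $\Ext^i_A(k,M)$ is finite dimensional for all $i$ and all finitely generated $M$.

Let $X$ be a complex which is bounded below. If $X$ has torsion cohomology then $\RG_\m(X)\cong X$, because the injective hull of a torsion module is torsion. If $\RHom_A(k,X)=0$ then $\RHom_A(T_n,X)=0$ for all $n$, and so $\RG_\m(X)=0$.

Fix a resolution $A\to I$ by injective graded bimodules. Its terms are injective on each side separately. The main objects of the paper are the complexes of bimodules
\begin{equation}\label{eq LE}
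L=\Gamma_\m(I),\qquad E=I/L=\varinjlim_n\Hom_A(A_{\geq n},I),
\end{equation}
where torsion is taken on the right. So $L=\RG_\m(A)$, and there is a triangle $L\to A\to E$ in $D(A^e)$.

We will use two forms of adjunction. For $X\in D(A^{\op})$, $N\in D(A)$ and $C\in D(A^e)$,
\begin{gather}
\RHom_{A^{\op}}(X,k)\cong(k\lt_AX)^*,\label{eq matlis}\\
\RHom_{A^{\op}}(X,\RHom_A(N,C))\cong\RHom_A(N,\RHom_{A^{\op}}(X,C)).\label{eq swap}
\end{gather}
Both sides of \eqref{eq swap} are equal to $\RHom_{A^e}(X\otimes_kN,C)$.

\begin{definition}[\cite{Ye}]
A \emph{dualizing complex} over $A$ is a bounded complex $C$ of graded bimodules with the following properties.
\begin{enumerate}
\item $C$ has finite injective dimension on each side.
\item The cohomology of $C$ is finitely generated on each side.
\item The natural maps $A\to\RHom_A(C,C)$ and $A\to\RHom_{A^{\op}}(C,C)$ are isomorphisms.
\end{enumerate}
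\end{definition}

For such a $C$, the functors $\RHom_A(-,C)$ and $\RHom_{A^{\op}}(-,C)$ are mutually inverse dualities between the bounded derived categories of finitely generated right and left modules \cite{Ye}. If $A$ has finite injective dimension on both sides, then $C=A$ is a dualizing complex. We need the following theorem only in \S\ref{sec gor}.

\begin{theorem}[{\cite[Theorem~6.3]{VdB}}]\label{thm vdb}
If $A$ satisfies $\chi$ and has finite cohomological dimension on both sides, then $L^*$ is a dualizing complex over $A$. \hfill $\Box$
\end{theorem}

\section{A criterion for finite cohomological dimension}

In this section we reduce the finiteness of $\lcd A$ to two properties of the complexes \eqref{eq LE}.

Let $M$ be a bounded complex of $A$-modules, with free resolution $P$ and injective resolution $J$. Since $P\otimes_AI$ is isomorphic to $M$ in $D(A)$, there is a quasi-isomorphism $P\otimes_AI\to J$. The subcomplex $P\otimes_AL$ consists of torsion modules, so it is sent into $\Gamma_\m(J)$. This defines a map
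\[
\mu_M\colon M\lt_AL\longrightarrow\RG_\m(M).
\]
It is natural in $M$, and its composite with $\RG_\m(M)\to M$ is induced by $L\to A$.

\begin{theorem}\label{thm criterion}
We have $\lcd A<\infty$ if and only if
\begin{enumerate}
\item $H^i_\m(A)=0$ for $i\gg0$, and
\item $k\lt_AE=0$.
\end{enumerate}
In this case $\mu_M$ is an isomorphism for every $M$, and $\lcd A$ is the largest $i$ for which $H^i_\m(A)\neq0$.
\end{theorem}

\begin{proof}
Suppose that $\lcd A<\infty$. Then $\RG_\m$ may be computed on any complex of $\Gamma_\m$-acyclic modules, even an unbounded one. The terms of $P\otimes_AI$ are direct sums of injective modules, and $\Gamma_\m(P\otimes_AI)=P\otimes_AL$. So $\mu_M$ is an isomorphism. Taking $M=k$ gives (2), and (1) is obvious.

Conversely, assume (1) and (2), and let $H^i_\m(A)=0$ for $i>d$. By (2) and induction on length, $T\lt_AL\to T$ is an isomorphism for every finite dimensional module $T$. Since $\RG_\m(T)=T$, this says that $\mu_T$ is an isomorphism.

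Now let $M$ be any module. A homogeneous element $\xi\in H^i_\m(M)$ is represented by a morphism $f\colon T\to M[i]$ in $D(A)$, where $T$ is a shift of some $T_n$. This means that $\xi$ is the image of $1\in T=H^0_\m(T)$ under $\RG_\m(f)$. As $\mu_T$ is an isomorphism and $\mu$ is natural, $\xi$ lies in the image of $H^i(M\lt_AL)$. That group is zero for $i>d$, and so $\lcd A\leq d$.
\end{proof}

The next lemma is how we will check condition (2).

\begin{lemma}\label{lem complete}
Suppose that $C\in D(A^e)$ has the following properties.
\begin{enumerate}
\item In any fixed degree, the complex $\RHom_{A^{\op}}(\RHom_A(A_{\geq n},A),C)$ is acyclic for all $n\gg0$.
\item The left module $k$ is isomorphic to $\RHom_A(N,C)$ for some $N\in D(A)$.
\end{enumerate}
Then $k\lt_AE=0$.
\end{lemma}

\begin{proof}
By \eqref{eq LE}, the complex $E$ is the direct limit of a sequence of complexes representing $\RHom_A(A_{\geq n},A)$. Thus $\RHom_{A^{\op}}(E,C)$ is the homotopy inverse limit of the complexes in (1). In each degree their cohomology is eventually zero, so $\RHom_{A^{\op}}(E,C)=0$. Using (2) and \eqref{eq swap},
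\[
\RHom_{A^{\op}}(E,k)\cong\RHom_A(N,\RHom_{A^{\op}}(E,C))=0.
\]
The lemma now follows from \eqref{eq matlis}.
\end{proof}

\section{Algebras with a dualizing complex}\label{sec dualizing}

Throughout this section $C$ is a dualizing complex over $A$. We first give a description of $L$ which shows that it is bounded, and which will be needed again in \S\ref{sec hilbert}.

The cohomology of $C$ vanishes in degrees less than some integer $b$. Replacing $C$ by the quasi-isomorphic subcomplex $C_{\geq b}$, we may assume that $C$ itself vanishes in these degrees. Truncating an injective bimodule resolution, we obtain a quasi-isomorphism $C\to J$, where $J$ is a bounded complex of bimodules which are injective as right modules. Then $A\to\Hom_A(C,J)$ is a quasi-isomorphism of complexes of bimodules. Note that the right action on $\Hom_A(C,J)$ comes from the left action on $C$. Put
\[
Y^{(n)}=\Hom_A(C/C_{\geq n},J),\qquad Y=\bigcup_nY^{(n)}\subseteq\Hom_A(C,J),\qquad Z=\RHom_A(k,C).
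\]
By duality, $Z$ is a bounded complex of left modules with finitely generated cohomology. It need not be finite dimensional, since we do not assume $\chi$. We regard it as a complex of bimodules on which $\m$ acts as zero from the right.

\begin{proposition}\label{prop filtration}
\begin{enumerate}
\item There is an isomorphism $L\cong Y$ in $D(A^e)$. In particular $L$ has bounded cohomology.
\item $Y^{(b)}=0$, and each $Y^{(n+1)}/Y^{(n)}$ is isomorphic in $D(A^e)$ to a finite direct sum of complexes $Z(n)[s]$, where $s$ lies in a finite set which does not depend on $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The complex $Y^{(n)}$ is killed on the right by $A_{\geq n-b}$, so $\RG_\m(Y)\cong Y$. Since $J$ is injective on the right, the quotient of $\Hom_A(C,J)$ by $Y$ is
\[
X=\varinjlim_n\Hom_A(C_{\geq n},J).
\]
It is enough to show that $\RHom_A(k,X)=0$, for then $\RG_\m(X)=0$ and $L\cong\RG_\m(Y)\cong Y$.

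The complexes in this limit are uniformly bounded, and $k$ has a resolution by finitely generated free modules. Therefore $\Ext^i_A(k,X)$ is the direct limit of the groups
\[
H^i\RHom_A(k,\RHom_A(C_{\geq n},C))\cong H^i\RHom_A(k\lt_AC_{\geq n},C).
\]
These are computed by spectral sequences, functorial in $n$, with terms
\[
\Ext^p_A\bigl(\Tor_q^A(k,C_{\geq n}),C\bigr),
\]
where $p$ lies in a fixed finite range. The cohomology of $C_{\geq n}$ is finitely generated on the left, so $\Tor_q^A(k,C_{\geq n})$ is finite dimensional. It is also concentrated in degrees $\geq n$. Hence for fixed $q$ and $n$, the map
\[
\Tor_q^A(k,C_{\geq n'})\longrightarrow\Tor_q^A(k,C_{\geq n})
\]
is zero once $n'\gg n$. So the direct limit of the spectral sequences is zero, as required.

(2) We have $Y^{(n+1)}/Y^{(n)}=\Hom_A(C_{\geq n}/C_{\geq n+1},J)$. The complex $C_{\geq n}/C_{\geq n+1}$ is killed by $\m$ on both sides. Its cohomology is finite dimensional and lies in the places occupied by $C$. It is therefore quasi-isomorphic to a finite direct sum of copies of $k(-n)$ in those places.
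\end{proof}

We can now prove Theorem~\ref{intro cd}.

\begin{theorem}\label{thm cd}
If $A$ has a dualizing complex, then $\lcd A$ and $\lcd A^{\op}$ are finite.
\end{theorem}

\begin{proof}
By symmetry it suffices to treat $\lcd A$. Condition (1) of Theorem~\ref{thm criterion} holds by Proposition~\ref{prop filtration}. For condition (2) we verify the hypotheses of Lemma~\ref{lem complete}.

Let $F$ be the minimal free resolution of the right module $A_{\geq n}$. Let $J'$ be a bounded complex of bimodules, quasi-isomorphic to $C$, whose terms are injective as left modules. The terms of $F$ are finitely generated and $J'$ is bounded, so
\[
\Hom_{A^{\op}}(\Hom_A(F,A),J')\cong F\otimes_AJ'.
\]
Thus $\RHom_{A^{\op}}(\RHom_A(A_{\geq n},A),C)\cong F\otimes_AC$, which vanishes in degrees less than $n+b$. This is the first hypothesis. The second holds by duality, with $N=\RHom_{A^{\op}}(k,C)$.
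\end{proof}

\section{The Gorenstein condition}\label{sec gor}

In this section we prove Theorem~\ref{intro gor}. We write $X^\vee$ for the derived dual $\RHom(X,A)$ of a complex of modules on either side. As we do not yet know that the injective dimension is finite, biduality is not available, and our first task is to prove it for $k$.

\begin{lemma}\label{lem reflexive}
Suppose that $\bigoplus_i\Ext^i_A(k,A)$ and $\bigoplus_i\Ext^i_{A^{\op}}(k,A)$ are one-dimensional. Then the natural map $k\to k^{\vee\vee}$ is an isomorphism.
\end{lemma}

\begin{proof}
Let the two nonzero groups occur for $i=d$ and $i=d'$ respectively. The torsion part of a minimal injective resolution of the left module $A$ is a single shift of $A^*$, in place $d'$. Hence $\RG_{\m^{\op}}(A)\cong U[-d']$, where $U$ is a nonzero bimodule which vanishes in large degrees.

Let $F$ be the minimal free resolution of the right module $k$, and let $G=\Hom_A(F,A)$. This complex represents $k^\vee$, so its only cohomology is a shift of $k$ in place $d$. The biduality map sends $1\in k$ to the class of the projection $\pi\colon G\to G^0=A$. Since $k^{\vee\vee}$ has one-dimensional total cohomology, we need only show that $\pi\neq0$ in $D(A^{\op})$.

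The map $\pi$ factors through the quotient complex $P=(G^0\to\dots\to G^d)$. Now $P\cong N[-d]$ for a left module $N$, and $G\to P$ induces an injection of $H^d(G)$ into the torsion submodule of $N$. So the lowest nonzero cohomology of $\RG_{\m^{\op}}(P)$ is in place $d$, and it contains $H^d(G)$.

On the other hand, $\RG_{\m^{\op}}(P)\cong(U\otimes_AP)[-d']$. By minimality, the first differential of $U\otimes_AP$ is given by right multiplication by elements of $\m$, so it kills the part of $U$ of top degree. Thus the lowest nonzero cohomology of $\RG_{\m^{\op}}(P)$ is in place $d'$, and the projection $P\to A$ embeds it in $U$.

It follows that $d=d'$ and that $\RG_{\m^{\op}}(\pi)$ is injective on $H^d(G)$. Hence $\pi\neq0$.
\end{proof}

\begin{theorem}\label{thm gor}
Under the hypothesis of Lemma~\ref{lem reflexive}, the algebra $A$ has finite injective dimension on both sides.
\end{theorem}

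\begin{proof}
As in the previous proof, $L\cong A^*(\ell)[-d]$ as a complex of right modules, for some $\ell$. In particular condition (1) of Theorem~\ref{thm criterion} holds.

By Lemma~\ref{lem reflexive} and induction on length, $T_n\cong T_n^{\vee\vee}$ under the natural map, and therefore $A_{\geq n}\cong(A_{\geq n})^{\vee\vee}$. Also, the left module $k$ is a shift of $k^\vee$. So Lemma~\ref{lem complete} applies with $C=A$, and Theorem~\ref{thm criterion} gives $\lcd A<\infty$ and $\RG_\m(M)\cong M\lt_AL$.

Let $M$ be finitely generated. Computing with a minimal resolution of $M$, we see that each $H^i_\m(M)$ vanishes in large degrees. The same is then true of $\Ext^i_A(k,M)\cong\Ext^i_A(k,\RG_\m(M))$. This space also vanishes in very negative degrees and is finite dimensional in each degree, so it is finite dimensional. Thus $A$ satisfies $\chi$ on the right.

The hypothesis is symmetric, so $\chi$ and finite cohomological dimension hold on the left as well. By Theorem~\ref{thm vdb}, the complex $L^*$ has finite injective dimension on the left. But $L^*\cong A(-\ell)[d]$ as a complex of left modules. Hence $A$ has finite left injective dimension, and the right side follows by symmetry.
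\end{proof}

\section{Hilbert series}\label{sec hilbert}

Our goal in this section is Theorem~\ref{intro rational}. When $k$ has a finite free resolution, the Euler characteristic of that resolution gives a linear recurrence for every Hilbert function. We will find a substitute for this resolution in the Hochschild homology of $L$.

For a subset $S\subseteq\ZZ$, let $\Lambda_S=\bigoplus_{i,j\in S}A_{j-i}$, with matrix multiplication, and let $e_i$ be its diagonal idempotents. A complex $X$ of graded $A$-bimodules gives a complex $X[S]=\bigoplus_{i,j\in S}X_{j-i}$ of $\Lambda_S$-bimodules. We let $\HH(S,X)$ be the normalized Hochschild complex of $\Lambda_S$ with coefficients in $X[S]$, relative to the idempotents $e_i$. Explicitly, it is the direct sum total complex of the double complex whose $p$th column is
\[
\bigoplus_{\substack{i_0<\dots<i_p\\ i_0,\dots,i_p\in S}}X_{i_0-i_p}\otimes A_{i_1-i_0}\otimes\dots\otimes A_{i_p-i_{p-1}}.
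\]
The horizontal differential is
\begin{align*}
x\otimes a_1\otimes\dots\otimes a_p\ \longmapsto\ &xa_1\otimes a_2\otimes\dots\otimes a_p\\
&+\sum_{l=1}^{p-1}(-1)^l\,x\otimes\dots\otimes a_la_{l+1}\otimes\dots\otimes a_p\\
&+(-1)^p\,a_px\otimes a_1\otimes\dots\otimes a_{p-1},
\end{align*}
where the terms are obtained by deleting $i_0$, $i_l$ and $i_p$ respectively. This construction is exact in $X$, preserves quasi-isomorphisms and commutes with direct limits.

We abbreviate $\HH(X)=\HH(\NN,X)$. Let $t$ act on this complex by adding $1$ to every index.

\begin{lemma}\label{lem hochschild}
\begin{enumerate}
\item $\HH(X)$ is a complex of free $k[t]$-modules, and $\HH(X)/t\HH(X)\cong(k\lt_AX)_0$.
\item If $X\m=0$, then $\HH(X)\cong k[t]\otimes_k(k\lt_AX)_0$.
\item $\HH(A)=k[t]$, concentrated in place $0$, with $t^j$ corresponding to $e_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The chains with $i_0=0$ span a space over which $\HH(X)$ is freely generated. The first term of the differential increases $i_0$, and the other terms preserve it. Those other terms form the differential of the bar complex computing $(k\lt_AX)_0$. This proves (1) and (2). Part (3) holds because $A$ vanishes in negative degrees.
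\end{proof}

The next proposition is the heart of the argument. It is valid in every characteristic.

\begin{proposition}\label{prop recurrence}
Suppose that $\lcd A<\infty$ and that $H_{-1}\HH(L)$ is a finitely generated $k[t]$-module. Then there is a polynomial $p=\sum p_jt^j\in k[t]$ with $p_0=1$ such that, for every finitely generated left module $M$,
\[
\sum_jp_j\dim_kM_{n-j}=0\quad\text{in }k,\text{ for all }n\gg0.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the polynomial.} The triangle $L\to A\to E$ gives an exact sequence
\[
H_0\HH(L)\longrightarrow k[t]\longrightarrow H_0\HH(E)\longrightarrow H_{-1}\HH(L).
\]
So $H_0\HH(E)$ is finitely generated over $k[t]$. By Theorem~\ref{thm criterion} we have $k\lt_AE=0$, so $t$ acts bijectively on $H_0\HH(E)$ by Lemma~\ref{lem hochschild}(1). By Nakayama's lemma, this module is killed by some $p\in k[t]$ with $p_0=1$. Hence $p$ is the image of a class $\alpha\in H_0\HH(L)$.

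\emph{Step 2: reduction to finite data.} Let $d=\lcd A$. Truncating $L$, we may assume that it is a complex of bimodules in places $0,\dots,d$, each of which is torsion on the right. A cycle representing $\alpha$ involves only indices in some interval $S=\{0,\dots,r\}$. Put $e=e_0+\dots+e_r$ and $\Lambda=\Lambda_S=e\Lambda_\ZZ e$. This is a finite dimensional algebra. Our cycle defines a class in the Hochschild homology $HH_0(\Lambda,L[S])$, whose image in $HH_0(\Lambda,\Lambda)$ is $\sum p_je_j$.

Consider the complex $eL[\ZZ]$ of $(\Lambda,\Lambda_\ZZ)$-bimodules. Since $L$ is torsion on the right, any finite set of its elements lies in a finite dimensional subcomplex of bimodules. So there is such a subcomplex $L'$ for which our class comes from some $\alpha'\in HH_0(\Lambda,L'e)$. The map $L\to A$ induces a morphism
\[
\epsilon\colon L'\longrightarrow e\Lambda_\ZZ
\]
in the derived category of $(\Lambda,\Lambda_\ZZ)$-bimodules, and $\epsilon e\colon L'e\to\Lambda$ sends $\alpha'$ to $\sum p_je_j$.

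\emph{Step 3: traces.} Let $M$ be a finitely generated left module. For each $n$, the space $\widetilde M=\bigoplus_{j\in\ZZ}M_{n-j}$ is a left $\Lambda_\ZZ$-module with $e_j\widetilde M=M_{n-j}$. Let $V=e\widetilde M$, a finite dimensional left $\Lambda$-module. We claim that for $n\gg0$ the composite
\begin{equation}\label{eq composite}
L'e\longrightarrow\Lambda\longrightarrow\End_k(V)
\end{equation}
is zero in the derived category of $\Lambda$-bimodules.

By adjunction, \eqref{eq composite} corresponds to the morphism $L'e\lt_\Lambda V\to V$ in $D(\Lambda^{\op})$ induced by $\epsilon$. This morphism factors as
\[
L'e\lt_\Lambda e\widetilde M\longrightarrow L'\lt_{\Lambda_\ZZ}\widetilde M\longrightarrow e\Lambda_\ZZ\lt_{\Lambda_\ZZ}\widetilde M=V.
\]
As a complex of right $\Lambda_\ZZ$-modules, $L'$ is filtered by finitely many simple modules in places $\leq d$. If $k_j$ is the simple module belonging to $e_j$, then
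\[
\Tor_q^{\Lambda_\ZZ}(k_j,\widetilde M)=\Tor_q^A(k,M)_{n-j}.
\]
For $n\gg0$ this vanishes for all $q\leq d$ and all the finitely many $j$ which occur. Then $L'\lt_{\Lambda_\ZZ}\widetilde M$ has cohomology only in negative places, so it has no nonzero morphism to the module $V$. This proves the claim.

By the claim, $\sum p_je_j$ maps to zero in $HH_0(\Lambda,\End_k(V))$. The trace of an endomorphism is a well defined linear function on that space, and the trace of $e_j$ on $V$ is $\dim_kM_{n-j}$. The proposition follows.
\end{proof}

It remains to check the finite generation hypothesis. When $\chi$ fails, the graded pieces of $H^i_\m(A)$ can be infinite dimensional, as they are for the rings of \cite{Ro}. So we cannot argue term by term, and we use the filtration of \S\ref{sec dualizing} instead.

\begin{lemma}\label{lem fg}
If $A$ has a dualizing complex, then $H_q\HH(L)$ is a finitely generated $k[t]$-module for every $q$.
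\end{lemma}

\begin{proof}
We use the notation of Proposition~\ref{prop filtration}. By Lemma~\ref{lem hochschild}(2),
\[
H_q\HH(Z(n))\cong k[t]\otimes_k\Tor_q^A(k,Z)_n.
\]
The space $\Tor_q^A(k,Z)$ is finite dimensional, because $Z$ is bounded with finitely generated cohomology. So for fixed $q$, the module $H_q\HH(Y^{(n+1)}/Y^{(n)})$ is finitely generated for all $n$ and is zero for $n\gg0$. By the long exact sequences, each $H_q\HH(Y^{(n)})$ is finitely generated, and the maps $H_q\HH(Y^{(n)})\to H_q\HH(Y^{(n+1)})$ are isomorphisms for $n\gg0$. Their direct limit is $H_q\HH(L)$.
\end{proof}

\begin{theorem}\label{thm rational}
Suppose that $\operatorname{char}k=0$ and that $A$ has a dualizing complex. There is a polynomial $p\in\QQ[t]$ with $p(0)=1$ such that, for every finitely generated left or right module $M$, the Hilbert series $h_M(t)=\sum_n(\dim_kM_n)t^n$ satisfies
\[
p(t)h_M(t)\in\QQ[t,t^{-1}].
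\]
The nonzero poles of $h_M$ are roots of unity, and the GK-dimension of $M$ is a finite integer.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm cd} and Lemma~\ref{lem fg}, Proposition~\ref{prop recurrence} applies. Choose a $\QQ$-linear map $k\to\QQ$ which sends $1$ to $1$, and apply it to the coefficients $p_j$. The result is a recurrence with rational coefficients and constant term $1$, which is eventually satisfied by the Hilbert function of every finitely generated left module. Multiplying its polynomial by the corresponding one for $A^{\op}$ gives $p$.

By Fatou's lemma on rational functions with integer coefficients, we can write $h_M=f/g$ in lowest terms, with $f\in\ZZ[t,t^{-1}]$, $g\in\ZZ[t]$ and $g(0)=1$. Since $A$ has subexponential growth \cite{SZ}, the polynomial $g$ has no zero in the open unit disc. The reciprocals of its zeros are thus algebraic integers all of whose conjugates have absolute value at most $1$. By Kronecker's theorem they are roots of unity. Hence $\dim_kM_n$ is eventually a quasi-polynomial in $n$, and the last assertion follows.
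\end{proof}

\begin{corollary}
In characteristic zero, a noetherian connected graded algebra of finite left and right injective dimension has a rational Hilbert series and finite integer GK-dimension. \hfill $\Box$
\end{corollary}

\section{Modules with bounded Hilbert function}\label{sec bounded}

In this section $k$ is algebraically closed, and $A$ is an arbitrary noetherian connected graded algebra. Since $A$ need not be strongly noetherian, its point modules need not form a projective scheme. Instead we compare a given sequence of modules with a single family over a regular affine variety. We need the following theorem of de Jong.

\begin{theorem}[{\cite[Theorem~5.1]{ASZ}}]\label{thm dejong}
For every field extension $K$ of the algebraically closed field $k$, the algebra $K\otimes_kA$ is noetherian. \hfill $\Box$
\end{theorem}

For a module or complex $X$ we write $X_{\leq r}=X/X_{>r}$.

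\begin{lemma}\label{lem family}
Let $V^{(1)},V^{(2)},\dots$ be left $A$-modules which vanish in negative degrees. Suppose that there are constants $g$ and $e$ such that each $V^{(s)}$ is generated in degrees $\leq g$ and has $\dim_kV^{(s)}_m\leq e$ for all $m$. Then there exist integers $\delta$, $c_q$ and $\rho_m$ (for $q,m\geq0$) with the following property. For every $r$ there are infinitely many $s$ for which there is a complex $F^{(s)}=(\cdots\to F^{(s)}_1\to F^{(s)}_0)$ of finitely generated free left $A$-modules such that
\begin{enumerate}
\item $F^{(s)}_q$ is generated in degrees between $0$ and $c_q$;
\item $H_q(F^{(s)})=0$ for $q>\delta$;
\item $\sum_q(-1)^q\dim_kH_q(F^{(s)})_m=\rho_m$ for all $m\geq0$;
\item $F^{(s)}_{\leq r}$ has homology only in place $0$, where it is isomorphic to $V^{(s)}_{\leq r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a nonprincipal ultrafilter on the indices $s$, and let $K$ be the corresponding ultrapower of $k$. Taking the ultraproduct of the $V^{(s)}$ in each degree gives a graded left module $V$ over $K\otimes A$. It is generated in degrees $\leq g$ and has finite dimensional graded pieces, so it is finitely presented by Theorem~\ref{thm dejong}.

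The entries of a presentation matrix lie in $B\otimes A$ for some finitely generated subalgebra $B\subseteq K$. After inverting one element we may assume that the domain $B$ is regular. The matrix presents a $B\otimes A$-module $N$, zero in negative degrees, with $K\otimes_BN\cong V$. By the Hilbert basis theorem $B\otimes A$ is noetherian, so $N$ has a resolution $F$ by finitely generated free $B\otimes A$-modules, generated in nonnegative degrees. Let $c_q$ bound the degrees of the generators of $F_q$. Let $\delta=\dim B$, and let $\rho_m$ be the rank of the $B$-module $N_m$.

Since $B$ is a finitely presented $k$-algebra, the inclusion $B\subseteq K$ is induced by homomorphisms $y_s\colon B\to k$, defined for almost all $s$ in the sense of the ultrafilter. Put $F^{(s)}=k\otimes_{B,y_s}F$. Then (1) is clear. Moreover
\[
H_q(F^{(s)})_m=\Tor_q^B(k,N_m),
\]
so (2) and (3) hold because $B$ is a regular domain of dimension $\delta$.

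Given $r$, choose $0\neq f\in B$ such that $N_m[f^{-1}]$ is free for all $m\leq r$. For almost all $s$ we have $y_s(f)\neq0$, and then $F^{(s)}_{\leq r}$ has homology only in place $0$, equal to $k\otimes_{B,y_s}N_{\leq r}$. The ultraproduct of these modules is $K\otimes_BN_{\leq r}\cong V_{\leq r}$. An isomorphism between two such modules is a finite list of invertible matrices satisfying finitely many linear equations. So $k\otimes_{B,y_s}N_{\leq r}\cong V^{(s)}_{\leq r}$ for almost all $s$, which is (4).
\end{proof}

The important point is that $\delta$ and the $c_q$ do not depend on $r$. We apply the lemma twice: once to the tails of a module, and once to the duals of its truncations, which are modules on the other side.

\begin{theorem}\label{thm bounded}
Let $M$ be a finitely generated module such that $\dim_kM_n$ is bounded.
\begin{enumerate}
\item The sequence $\dim_kM_n$ is eventually periodic.
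\item $H^i_\m(M)=0$ for $i\gg0$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By symmetry we may take $M$ to be a left module. By Lemma~\ref{lem tails}, we can apply Lemma~\ref{lem family} to the modules $V^{(s)}=M_{\geq s}(s)$. Choose $r$ so large that, for all $q\leq\delta+1$, we have $r\geq c_q$ and $\Tor_q^A(k,V^{(s)})_{>r}=0$ for all $s$. Let $s$ be one of the infinitely many indices provided for this $r$.

The module $H_0(F^{(s)})$ has its generators and relations in degrees $\leq r$. So the isomorphism in Lemma~\ref{lem family}(4) extends to a map $F^{(s)}\to V^{(s)}$. Let $Q$ be its cone. Then $Q$ is acyclic in degrees $\leq r$, and $H_q(Q)=0$ for $q>\delta+1$. By the choice of $r$, we also have $\Tor_q^A(k,Q)_{>r}=0$ for $q\leq\delta+1$.

Suppose that $Q$ is not acyclic, and let $m>r$ be the least degree in which it has homology. Then $\Tor_q^A(k,Q)_m\cong H_q(Q)_m$ for all $q$, and this is nonzero for some $q\leq\delta+1$, a contradiction. Hence $F^{(s)}$ is a resolution of $V^{(s)}$, and Lemma~\ref{lem family}(3) gives $\dim_kM_{s+m}=\rho_m$ for all $m\geq0$. Since this holds for two different values of $s$, the Hilbert function is eventually periodic.

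(2) Now let $M$ be a right module. Factoring out its torsion does not change $H^i_\m(M)$ for $i\geq1$, so we may assume that $\Gamma_\m(M)=0$. Let $V^{(s)}$ be the submodule $(M^*)_{\geq-s}$ of the left module $M^*$, shifted so that
\[
V^{(s)}_m=(M_{s-m})^*\qquad(m\geq0).
\]
Let $A$ be generated in degrees $\leq g$. As $M$ is torsionfree, the map
\[
M_{s-m}\longrightarrow\bigoplus_{l=1}^g\Hom_k(A_l,M_{s-m+l})
\]
is injective. Dualizing for $m\geq g$, we see that $V^{(s)}$ is generated in degrees $\leq g$. So Lemma~\ref{lem family} applies, and yields $\delta$ and the $c_q$.

Fix $i>\delta$ and $j\in\ZZ$. We will show that $\Ext^i_A(A_{\geq n},M)_j=0$ for infinitely many $n$. This suffices, since $H^{i+1}_\m(M)_j$ is the direct limit of these groups.

By Lemma~\ref{lem tails}, there is a constant $c$ such that, for all $n$, the terms $G_0,\dots,G_{i+1}$ of the minimal resolution $G$ of $A_{\geq n}$ are generated in degrees from $n$ to $n+c$. Put $r=\max(c,c_{i+1})$. Let $s$ be a large index provided by Lemma~\ref{lem family} for this $r$, and let $n=s-j-r$. Then
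\[
\bigl(\Ext^i_A(A_{\geq n},M)_j\bigr)^*\cong\Tor_i^A(A_{\geq n},M^*)_{-j}\cong\Tor_i^A(A_{\geq n},V^{(s)})_{n+r}.
\]
The second isomorphism holds because $(G_q\otimes_AM^*)_{-j}$ involves $M^*$ only in degrees $\geq-j-n-c\geq-s$, for $q\leq i+1$.

Since $G$ is generated in degrees $\geq n$, the complex $(G\otimes_AX)_{n+r}$ depends only on $X_{\leq r}$. By Lemma~\ref{lem family}(4), the last group is therefore isomorphic to the middle term of the exact sequence
\[
\Tor_{i+1}^A(T_n,F^{(s)})_{n+r}\longrightarrow\Tor_i^A(A_{\geq n},F^{(s)})_{n+r}\longrightarrow H_i(F^{(s)})_{n+r}.
\]
The right hand term is zero because $i>\delta$. The left hand term is a subquotient of $(T_n\otimes_AF^{(s)}_{i+1})_{n+r}$. That space is zero, because $T_n$ vanishes in degrees $\geq n$ and $F^{(s)}_{i+1}$ is generated in degrees $\leq r$. So the middle term vanishes, as we wished to show.
\end{proof}

\section{What remains open}\label{sec remarks}

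By Theorem~\ref{thm criterion}, the question of Stafford and Van den Bergh is equivalent to asking whether every noetherian connected graded algebra satisfies both $H^i_\m(A)=0$ for $i\gg0$ and $k\lt_AE=0$. We have proved these two statements under the hypotheses of Theorems~\ref{thm cd} and~\ref{thm gor}, and not in general.

In characteristic zero, Proposition~\ref{prop recurrence} shows that finite cohomological dimension implies rationality of Hilbert series as soon as the single $k[t]$-module $H_{-1}\HH(L)$ is finitely generated. We do not know whether this finite generation is automatic. In characteristic $p$, the proposition gives a recurrence for Hilbert functions only modulo $p$.

\end{document}
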